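\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\bd}{\mathbf d}
\newcommand{\hZ}{\widehat Z}
\newcommand{\hL}{\widehat L}
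\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Saturation for symmetric pairs]{Saturation and a Cartan--Helgason theorem for all $K$-types of symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(\fg,\fk)$ be a complex symmetric pair with $\fg$ semisimple, and let $V(\lambda)$ and $W(\mu)$ be irreducible representations of $\fg$ and $\fk$. Known linear inequalities decide whether $W(N\mu)$ occurs in $V(N\lambda)$ for some $N\geq1$. We prove that $N$ can be taken to be an absolute constant, provided that $\lambda$ and $\mu$ satisfy the necessary congruence modulo roots. The value $N=120$ works for every symmetric pair. For an irreducible pair some $N\leq12$ always works. For all classical pairs $N=2$ works, and this is best possible. Thus every symmetric pair has a saturation theorem of the kind known for tensor products. Up to this fixed dilation, we obtain a Cartan--Helgason theorem for every homogeneous vector bundle over a simply connected compact symmetric space.
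\end{abstract}

\keywords{Cartan--Helgason theorem, symmetric pair, branching rule, saturation, flag variety}
\subjclass[2020]{17B10, 22E46, 14M15, 14L24, 43A85}
\maketitle

\section*{Introduction}

\subsection*{Cartan--Helgason theorem}
This paper extends the Cartan--Helgason theorem to all representations of a symmetric subgroup, up to a dilation of the highest weights by an absolute constant.

Let $G$ be a simply connected complex semisimple group with an involution $\theta$. The group $K=G^\theta$ is connected and reductive. Write $V(\lambda)$ and $W(\mu)$ for the irreducible representations of $G$ and $K$ with highest weights $\lambda$ and $\mu$, and put
\[
m(\lambda,\mu)=\dim\Hom_K(W(\mu),V(\lambda)).
\]
If $K_c\subseteq G_c$ are compact forms, this is the multiplicity of $V(\lambda)$ in the space $L^2(G_c/K_c,W(\mu))$ of sections of a homogeneous vector bundle.

The Cartan--Helgason theorem says when $m(\lambda,0)\neq0$. Criteria of the same kind were found by Schlichtkrull \cite{Sch84} for one-dimensional $W(\mu)$, by Camporesi \cite{Cam05} for rank one spaces, and by Weiske, Yu and Zhang \cite{WYZ23} for quaternionic pairs and representations of the ideal $\fsl_2\subseteq\fk$. These criteria combine linear conditions with parity conditions. We show that for every pair and every $\mu$ the conditions which are not linear disappear after a bounded dilation.

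\subsection*{Branching cones and saturation}
Let $\cC$ be the set of pairs $(\lambda,\mu)$ of dominant integral weights with $m(N\lambda,N\mu)\neq0$ for some $N\geq1$. A pair lies in $\cC$ exactly when $\mu$ lies in the projection to $i\fk_c^*$ of the coadjoint orbit $G_c\lambda$. This is equivalent to finitely many explicit linear inequalities; see Berenstein--Sjamaar \cite{BS00} for both facts and Ressayre \cite{Res10} for a minimal list. These descriptions do not say how large $N$ has to be.

Let $T_K$ be a maximal torus of $K$, and let $\Sigma$ be the set of nonzero weights of $T_K$ in $\fg$. Call $(\lambda,\mu)$ \emph{compatible} if
\[
\lambda|_{T_K}-\mu\in\ZZ\Sigma .
\]
This is necessary for $m(\lambda,\mu)\neq0$. An integer $d\geq1$ is a \emph{saturation factor} for $(\fg,\fk)$ if $m(d\lambda,d\mu)\neq0$ for every compatible $(\lambda,\mu)\in\cC$. Each single pair has some saturation factor, by finite generation. The problem is to find one which does not grow with the rank.

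The pair is \emph{irreducible} if $\fg$ has no proper nonzero $\theta$-stable ideal. Every pair is a product of irreducible ones. For an irreducible pair, $\Sigma$ is an irreducible root system, possibly non-reduced \cite[Ch.~X, \S5]{Hel78}; see Table~\ref{tab}. The pair is \emph{classical} if all simple ideals of $\fg$ have type $A$, $B$, $C$ or $D$.

\subsection*{Main theorems}
The model for our results is the following statement, in which $\mathfrak a+\mathfrak h_{\mathfrak m}$ is a maximally split Cartan subalgebra with compact part $\mathfrak h_{\mathfrak m}$.

\begin{thmalph}[{\cite[Ch.~V, Theorem 4.1]{Hel00}}]
One has $m(\lambda,0)\neq0$ if and only if $\lambda|_{\mathfrak h_{\mathfrak m}}=0$ and $(\lambda,\alpha)/(\alpha,\alpha)\in\ZZ_{\geq0}$ for all positive restricted roots $\alpha$.
\end{thmalph}

Here the second condition follows from the first once $\lambda$ is replaced by $2\lambda$. Our first theorem is the analogue of this fact for arbitrary $\mu$.

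\begin{thmalph}[See Theorem~\ref{thm:main}]\label{B}
Let $(\fg,\fk)$ be irreducible and let $(\lambda,\mu)\in\cC$ be compatible. Then
\[
m(2k\lambda,2k\mu)\neq0
\]
for some coefficient $k$ of the highest root of $\Sigma$; in particular $k\leq6$. Consequently $120$ is a saturation factor for every symmetric pair.
\end{thmalph}

For the quaternionic pairs of $\fg_2$, $\mathfrak f_4$, $\mathfrak e_6$, $\mathfrak e_7$, $\mathfrak e_8$ this gives the saturation factors $12$, $24$, $12$, $24$, $120$. For the infinite families we find the optimal constant.

\begin{thmalph}[See Theorem~\ref{thm:classical}]\label{C}
The number $2$ is a saturation factor for every classical symmetric pair.
\end{thmalph}

This covers $\fso_n\subset\fsl_n$, $\fso_{n_1}+\fso_{n_2}\subset\fso_{n_1+n_2}$ and $\fsp_{2n_1}+\fsp_{2n_2}\subset\fsp_{2n_1+2n_2}$, with spin weights allowed and with no stable range assumption. The factor $1$ fails already for $\fso_3\subset\fsl_3$ with $V(\lambda)=\CC^3$ and $\mu=0$.

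\begin{thmalph}[See Corollary~\ref{cor:CH}]\label{D}
Let $d=2$ if $(\fg,\fk)$ is classical and $d=120$ otherwise. Suppose that $(\lambda,\mu)$ is $d$ times a compatible pair. Then $V(\lambda)$ occurs in $L^2(G_c/K_c,W(\mu))$ if and only if $\mu$ lies in the projection of the coadjoint orbit $G_c\lambda$.
\end{thmalph}

\subsection*{Methods}
Let $X$ be the flag variety of $G$ and $C\subseteq X$ a closed $K$-orbit. The number $m(\lambda,\mu)$ counts $K$-invariant sections of a line bundle on $X\times C$. We construct a $G$-invariant section on $X^3$ whose pull-back under $(x,y)\mapsto(x,y,\theta x)$ is nonzero. This map accounts for the factor $2$ in Theorem~\ref{B}.

The construction is an induction over a family of $K$-varieties built from Schubert cells and $K$-orbits. We divide the $K$-invariant sections by an equation of the boundary until one of them survives on a boundary divisor, and then pass to that divisor. Each step introduces a denominator. The main point is that all these denominators divide a single number, the order of a character of one stabilizer, and this number is at most $6$. We then retrace the steps on Bott--Samelson varieties of $G$, where sections extend by the Kawamata--Viehweg theorem. For classical pairs a second argument, using Frobenius splitting, avoids the passage to $X^3$.

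Several ingredients come from earlier work. Descending along Schubert divisors with rational exponents is the geometric idea behind Lakshmibai--Seshadri paths \cite{Lit94}. Restricting invariants of a larger group to prove saturation is an idea of Belkale and Kumar \cite{BK10}. The stabilizer computation follows the descent criteria in \cite{Kum08,Bus16}. Detecting a splitting by iterated residues goes back to \cite{MR85,LMP98}.

\subsection*{Further questions and related results}
For the group case $\fk\subset\fk+\fk$, saturation is a statement about tensor products. Knutson and Tao \cite{KT99} proved it with factor $1$ in type $A$. Kapovich and Millson \cite{KM08} obtained, in every type, the square of the least common multiple of the coefficients of the highest root. Factor $2$ for classical groups was studied in \cite{BK10,Sam12,HS15}, and factor $1$ for even spin groups is proved in \cite{OAI26}. So Theorem~\ref{C} is known in the group case. It is also known for Hermitian pairs, whose branching multiplicities are special tensor product multiplicities.

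Much less was available for the other pairs. Pasquier and Ressayre \cite{PR13} proved saturation for $\fso_{2n-1}\subset\fso_{2n}$, $\fso_9\subset\mathfrak f_4$, $\mathfrak f_4\subset\mathfrak e_6$, and for $\fsp_{2n}\subset\fsl_{2n}$ with $n\leq5$. Fei \cite{Fei26} has recently given polyhedral models for some particular pairs. We know of no earlier saturation factor valid for all symmetric pairs.

We do not claim that the constants for exceptional pairs are optimal. The formulas of \cite{WYZ23} show that $2$ suffices for the $K$-types treated there, and we do not know whether $2$ is a saturation factor for every symmetric pair. Our results also leave open which undilated pairs in $\cC$ have multiplicity zero.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} recalls the structure of $K$-orbits and bounds the stabilizers. Section~\ref{sec:BS} proves an extension result on Bott--Samelson varieties. Section~\ref{sec:red} sets up the induction and its three steps, and Section~\ref{sec:proof} completes it. The classical pairs are treated in Section~\ref{sec:classical}. Appendix~\ref{app:frob} contains the argument in positive characteristic, and Appendix~\ref{app:tab} lists the constants.

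\section{Preliminaries}\label{sec:prelim}

\subsection{The flag variety and its $K$-orbits}
Let $P$, $Q$, $\Phi$, $\Pi$ and $\cW$ be the weight lattice, root lattice, roots, simple roots and Weyl group of the abstract Cartan subgroup of $G$. Let $\rho$ be the sum of the fundamental weights $\varpi_\alpha$. For $J\subseteq\Pi$ let $X_J$ be the variety of parabolic subgroups whose Levi factor has simple roots $J$. The fibres of $X\to X_{\{\alpha\}}$ are called \emph{$\alpha$-lines}.

Line bundles are written additively. Each $\nu\in P$ defines a $G$-linearized line bundle on $X$, normalized so that its space of sections is $V(\nu)$ for dominant $\nu$. Its pull-back under a map $x$ to $X$ is denoted by $\nu[x]$. On the variety of pairs $(x,y)$ lying on a common $\alpha$-line one has
\begin{equation}\label{eq:basic}
\nu[x]=(s_\alpha\nu)[y]+\langle\nu,\alpha^\vee\rangle\{x=y\}.
\end{equation}
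Relative position is normalized by $\pos(gB,gwB)=w$. Thus $\nu[x]=(w^{-1}\nu)[y]$ on the set where $\pos(x,y)=w$.

The involution $\theta$ acts on $X$, and it acts on $P$ and $\cW$ by a diagram automorphism. We have $(\theta\nu)[\theta x]=\nu[x]$ as $K$-linearized bundles. To a $K$-orbit $O\subseteq X$ attach
\[
v_O=\pos(y,\theta y)\quad(y\in O),\qquad\theta_O=v_O\theta .
\]
Then $\theta_O$ is the involution of $P$ induced by $\theta$ on a $\theta$-stable maximal torus fixing $y$. A root $\alpha\in\Pi$ is \emph{imaginary} for $O$ if $\theta_O\alpha=\alpha$, and \emph{real} if $\theta_O\alpha=-\alpha$. Otherwise it is a \emph{complex ascent} or a \emph{complex descent}, according as $\theta_O\alpha$ is positive or negative. An imaginary root $\alpha$ is \emph{compact} if $O$ is a union of $\alpha$-lines, and \emph{noncompact} if not. The following facts are standard.

\begin{lemma}[\cite{Spr85,RS90}]\label{lem:orbits}
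Let $y\in O$, $v=v_O$, $\alpha\in\Pi$ and $s=s_\alpha$. Let $E$ be the $\alpha$-line through $y$.
\begin{enumerate}[label=(\roman*)]
\item The character group of the stabilizer $K_y$ is $P/(1-\theta_O)P$. The orbit $O$ is closed if and only if $v=1$, and it is then isomorphic to the flag variety of $K$.
\item If $\alpha$ is a complex ascent, there is an orbit $O^+$ with $E\cap O^+=E\setminus\{y\}$. Moreover $v_{O^+}=sv\theta(s)$ has length $\ell(v)+2$. The root $\alpha$ is a complex descent for $O^+$, and all complex descents arise in this way.
\item If $\alpha$ is noncompact, there are an orbit $O^+$ and a second point $y_1\in E$ with $E\cap O^+=E\setminus\{y,y_1\}$, and $K_y$ is transitive on this set. Moreover $v_{O^+}=sv=v\theta(s)$ has length $\ell(v)+1$. The root $\alpha$ is real for $O^+$, and all real simple roots arise in this way.
\item In (ii) and (iii) the set $O\cup O^+$ is smooth and locally closed, and $O$ is a divisor in it. In all other cases $\overline O$ is a union of $\alpha$-lines.
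\item Suppose that $O$ has no complex descent, and let $I$ be its set of real simple roots. Then $v$ is the longest element of $\cW_I$, and $\overline O$ is the preimage of a closed orbit in $X_I$. The components of $\overline O\setminus O$ are the closures of the orbits $O'$ with $O=O'^+$ as in (iii).
\end{enumerate}
\end{lemma}

\subsection{Fractional sections}
Let $M$ be a linearized $\QQ$-line bundle on a normal variety. A \emph{$\QQ$-section} of $M$ is a formal root $\sigma=h^{1/N}$ of a nonzero section $h$ of $NM$. Its divisor is $\Div\sigma=\frac1N\Div h$. Two roots with proportional powers are identified, and $\sigma$ is called invariant if $h$ can be chosen invariant. We shall use two general facts.

\smallskip
(B) Let $Z$ be normal and projective, and let $M$ be pulled back from a projective variety $S$. A section of $M$ over a dense open subset of $Z$ extends to $Z$ if and only if it is bounded for a Hermitian metric on $M$ over $S$. Hence global $\QQ$-sections can be pulled back along maps over $S$ which are defined only on open subsets.

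\smallskip
(F) Suppose in addition that $Z\to S$ is $K$-equivariant and that $M$ is semiample on $S$. Put $R(Z)=\bigoplus_NH^0(Z,NM)^K$, with $N$ running over the multiples of a sufficiently divisible integer. Since $K$ is reductive, $R(Z)$ is finitely generated and finite over $R(S)$. Therefore the property $\Proj R(Z)\neq\emptyset$ depends only on the image of $Z$ in $S$. Also, any homomorphism $R(Z)\to R(Z')$ of graded $R(S)$-algebras induces a morphism $\Proj R(Z')\to\Proj R(Z)$, which is onto if the homomorphism is injective. Every point of $\Proj R(Z)$ is the image of a point of $Z$.

\subsection{The local index}\label{sec:index}
Fix $(\lambda,\mu)\in\cC$, and let $C$ be the flag variety of $K$. Let $L$ be the $K$-linearized line bundle on $X\times C$ with $H^0(nL)=V(n\lambda)\otimes W(n\mu)^*$. Put
\[
R_n=H^0(X\times C,nL)^K,\qquad R=\bigoplus_{n\geq0}R_n,\qquad Y=\Proj R .
\]
Then $\dim R_n=m(n\lambda,n\mu)$ and $Y\neq\emptyset$. As $R$ is a domain, $R_n\neq0$ implies $R_{n'}\neq0$ for all multiples $n'$ of $n$. For $q\in Y$ define
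\[
k(q)=\gcd\{n\geq1:\text{some element of $R_n$ does not vanish at $q$}\}.
\]

\begin{lemma}\label{lem:index}
If $(\fg,\fk)$ is irreducible and $(\lambda,\mu)$ is compatible, then each $k(q)$ divides a coefficient of the highest root of $\Sigma$.
\end{lemma}

\begin{proof}
The bundle $L$ comes from an ample bundle on a product $S$ of partial flag varieties of $G$ and $K$. The quotient by $K$ of the affine cone over $S$ is $\Spec R$. A point of $\Spec R$ above $q$ is fixed by the $k(q)$-th roots of unity. These roots therefore preserve the unique closed $K$-orbit above that point. So there are a semistable point $z\in S$ and an element $t\in K_z$ acting on $L_z$ by a primitive $k(q)$-th root of unity. Passing to the semisimple part and conjugating, we may assume $t\in T_K$.

The component of $S^t$ through $z$ is projective and homogeneous under $(G^t\times K^t)^\circ$. It contains a $T_K$-fixed point $z_0$. The weight $\chi$ of $L_{z_0}$ is the restriction of a weight of $V(\lambda)$ minus a weight of $W(\mu)$. Hence $\chi\in\ZZ\Sigma$.

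Let $\Psi=\{\beta\in\Sigma:\beta(t)=1\}$, and let $A\subseteq T_K$ be the common kernel of $\Psi$. The group $A$ contains $t$ and centralizes $(G^t)^\circ$. So it fixes $z$ and acts on $L_z$ by $\chi$. Since $z$ is semistable, a multiple of $\chi$ is trivial on $A$. Thus $\chi\in\QQ\Psi$.

Write the elliptic part of $t$ as $\exp(2\pi iH)$. Then $\beta(H)\in\ZZ$ for $\beta\in\Psi$, and $k(q)$ is the denominator of $\chi(H)$. Consider the alcoves cut out by the hyperplanes $\beta=n$, for $\beta\in\Sigma$ and $n\in\ZZ$. Let $H_0$ be a vertex of the smallest closed face containing $H$. Every $\beta\in\Psi$ is constant on this face, so $\chi(H)=\chi(H_0)$. Under the affine Weyl group, $H_0$ is conjugate to $0$ or to a fundamental coweight divided by the corresponding coefficient $k$ of the highest root. Hence $kH_0$ is integral on $\ZZ\Sigma$ for some coefficient $k$, and $k(q)$ divides $k$.
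\end{proof}

\section{Extension of sections on Bott--Samelson varieties}\label{sec:BS}

Let $(s_1,\dots,s_l)$, with $s_i=s_{\alpha_i}$, be any word in the simple reflections. It need not be reduced. Put
\[
\hZ=\{(x_0,\dots,x_l)\in X^{l+1}:\pos(x_{i-1},x_i)\in\{1,s_i\}\text{ for all }i\}.
\]
This is a smooth projective $G$-variety. The divisors $D_i=\{x_{i-1}=x_i\}$ have simple normal crossings, and $D_i$ is the variety attached to the word with $s_i$ deleted. Let $\hZ^\circ$ be their complement. Induction on $l$ and \eqref{eq:basic} give the canonical class
\begin{equation}\label{eq:canonical}
\omega_{\hZ}=-\rho[x_0]-\rho[x_l]-\sum_iD_i .
\end{equation}

Fix an index $r$. The projection to $x_r$ is a tower of $\PP^1$-bundles with sections $D_i$. So every $\QQ$-line bundle $M$ has a unique expression
\begin{equation}\label{eq:expansion}
M=\chi[x_r]+\sum_ib_iD_i,\qquad\chi\in P_\QQ,\quad b_i\in\QQ .
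\end{equation}
It is a line bundle exactly when $\chi\in P$ and all $b_i\in\ZZ$. Line bundles have unique $G$-linearizations, and a section with $G$-stable divisor is invariant. Call a $\QQ$-section $\sigma$ \emph{$n$-integral} if it is invariant and $n\Div\sigma$ has integer coefficients on $\hZ^\circ$.

\begin{proposition}\label{prop:ext}
Let $M$ be as in \eqref{eq:expansion}.
\begin{enumerate}[label=(\roman*)]
\item If $\sigma$ is an $n$-integral $\QQ$-section of $M$, then $n\chi\in P$ and $n\ord_{D_i}\sigma\equiv nb_i\pmod\ZZ$ for all $i$.
\item Suppose that $M$ is nef and that $nb_j\in\ZZ$ for all $j$ in a set $F$. Then every $n$-integral $\QQ$-section of $M$ on $\bigcap_{j\in F}D_j$ extends to an $n$-integral $\QQ$-section on $\hZ$.
\end{enumerate}
\end{proposition}

\begin{proof}
Replacing $M$ by $nM$, we may take $n=1$. Then (i) holds because $M-\sum_i(\ord_{D_i}\sigma)D_i$ is the class of an integral divisor.

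For (ii), note that restriction to $D_j$, for $j\in F$, changes the other coefficients $b_i$ by integers and $\chi$ by an element of $P$. So it suffices to treat $F=\{j\}$. Let $\sigma'$ be the given section on $D_j$, and let $c_i\in[0,1)$ be the fractional part of $b_i$. Thus $c_j=0$. By (i) applied to $D_j$, the class $A=M-\sum_ic_iD_i$ is a line bundle and
\[
\Div\sigma'=\Div h'+\sum_{i\neq j}c_iD_i|_{D_j}
\]
for an invariant regular section $h'$ of $A|_{D_j}$. By \eqref{eq:canonical},
\[
A-D_j-\omega_{\hZ}=M+\rho[x_0]+\rho[x_l]+\sum_{i\neq j}(1-c_i)D_i .
\]

For suitable arbitrarily small rational $\epsilon_i>0$, the class $\rho[x_0]+\sum_{i<j}\epsilon_iD_i$ is ample on the variety of the word $(s_1,\dots,s_{j-1})$. Indeed, each $D_i$ is relatively ample for its step of the tower. In the same way $\rho[x_l]+\sum_{i>j}\epsilon_iD_i$ is ample on the variety of $(s_{j+1},\dots,s_l)$. Now $\hZ$ is a closed subvariety of the product of these two varieties. Hence $A-D_j-\omega_{\hZ}$ is the sum of an ample class and a normal crossing divisor with coefficients in $(0,1)$.

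The Kawamata--Viehweg theorem \cite[Theorem 9.1.18]{Laz04} gives $H^1(\hZ,A-D_j)=0$. So $h'$ extends to a section $h$ of $A$, and $h$ can be chosen invariant since $G$ is reductive. The $\QQ$-section with divisor $\Div h+\sum_ic_iD_i$ is the required extension.
\end{proof}

\section{Reductions along $K$-orbits}\label{sec:red}

\subsection{Data and certificates}
A \emph{datum} is a quadruple $\bd=(u,O,\lambda,\xi)$, where $u\in\cW$, $O$ is a $K$-orbit in $X$, and $\lambda,\xi\in P_\QQ$ are dominant weights with $\theta_O\xi=\xi$. We write
\[
v=v_O,\qquad J=\{\alpha\in\Pi:\langle\xi,\alpha^\vee\rangle=0\},\qquad\delta=u^{-1}\lambda,\qquad\eta=\tfrac12(\delta+\theta_O\delta).
\]
The weights $\xi$ and $\theta\xi=v^{-1}\xi$ are both dominant. Hence
\begin{equation}\label{eq:fix}
\theta\xi=\xi=v\xi,\qquad v\in\cW_J .
\end{equation}

We attach two varieties to $\bd$. The first is the $K$-variety
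\[
Z^\circ=\{(x,y)\in X\times O:\pos(x,y)=u\},\qquad\text{with}\quad L=\lambda[x]+\xi[y].
\]
Let $Z$ be the normalization of its closure in $X\times X$. The bundle $L$ comes from a semiample bundle on $X\times X_J$, so (F) applies. Put $Y(\bd)=\Proj R(Z)$, and call $\bd$ \emph{effective} if $Y(\bd)\neq\emptyset$. A $\QQ$-section $\sigma$ of $L$ on $Z$ is \emph{$n$-integral} if it is $K$-invariant and $n\Div\sigma$ has integer coefficients on $Z^\circ$.

The second is the $G$-variety
\[
\hZ^\circ=\{(x,y,y',x'):\pos(x,y)=u,\ \pos(y,y')=v,\ \pos(x',y')=\theta(u)\},
\]
with
\[
\hL=\lambda[x]+2\xi[y']+(\theta\lambda)[x'] .
\]
Choose reduced words $\mathbf u,\mathbf v$ for $u,v$, and let $\bar{\mathbf u}$ be the reverse of $\theta(\mathbf u)$. The word $\mathbf u\mathbf v\bar{\mathbf u}$ gives a compactification $\hZ$ as in Section~\ref{sec:BS}. By \eqref{eq:fix} all flags from $y$ to $y'$ have the same image in $X_J$. The bundle $\hL$ is nef and comes from $X\times X_J\times X$. By (B) its $\QQ$-sections do not depend on the reduced words.

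We always expand $\hL$ as in \eqref{eq:expansion} with $x_r=y'$. By \eqref{eq:basic},
\begin{equation}\label{eq:coeff}
\chi=v^{-1}\delta+\theta\delta+2\xi,\qquad b_i=\langle\lambda,s_1\cdots s_{i-1}\alpha_i^\vee\rangle\quad(i\leq r),
\end{equation}
and each letter of $\bar{\mathbf u}$ has the same coefficient as the corresponding letter of $\mathbf u$.

The two varieties are linked by the map
\[
\iota:Z^\circ\to\hZ^\circ,\qquad\iota(x,y)=(x,y,\theta y,\theta x),
\]
for which $\iota^*\hL=2L$.

\begin{definition}
A \emph{certificate} for $\bd$ consists of a point $q\in Y(\bd)$ and an integer $a\geq1$ such that:
\begin{enumerate}[label=(C\arabic*)]
\item if an $n$-integral $\QQ$-section of $L$ does not vanish at $q$, then $a$ divides $n$;
\item there is an $a$-integral $\QQ$-section $\hat\sigma$ of $\hL$ on $\hZ$ with $\iota^*\hat\sigma\neq0$.
\end{enumerate}
\end{definition}

We shall prove that every effective datum has a certificate. The next lemma is used to check (C1).

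\begin{lemma}\label{lem:int}
Let $\sigma$ be an $n$-integral $\QQ$-section of $L$. Over $Z^\circ$ one can write $\sigma^n=hg$, where $h$ is an invariant section of $\nu[x]$ for some $\nu\in P$, and $g$ is a nowhere vanishing invariant $\QQ$-section of $nL-\nu[x]$. If $\alpha\in J$ is imaginary for $O$, then $n\langle\delta,\alpha^\vee\rangle\in\ZZ$.
\end{lemma}

\begin{proof}
The variety $Z^\circ$ is a homogeneous bundle over $O$ whose fibre is an affine space. So $\Pic^K(Z^\circ)$ is the character group $P/(1-\theta_O)P$ of $K_y$, and $\nu[x]$ has class $u^{-1}\nu$. The invariant divisor $n\Div\sigma$ on $Z^\circ$ is therefore the divisor of an invariant section $h$ of some $\nu[x]$. Put $g=\sigma^n/h$. The existence of $g$ shows that $n(\delta+\xi)-u^{-1}\nu\in(1-\theta_O)P_\QQ$. Now pair with $\alpha^\vee$.
\end{proof}

\subsection{Passing to a boundary divisor}
A \emph{facet} of $\bd$ is a datum $\bd'$ of one of the following two kinds:
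\begin{enumerate}[label=(\alph*)]
\item $\bd'=(u',O,\lambda,\xi)$, where $u'<u$ in the Bruhat order and $\ell(u')=\ell(u)-1$;
\item $\bd'=(u,O',\lambda,\xi)$, where $O=O'^+$ for a noncompact root $\alpha$ of $O'$.
\end{enumerate}
In (b) the root $\alpha$ is real for $O$. So $\alpha\in J$, and $\theta_{O'}=s_\alpha\theta_O$ fixes $\xi$ as required.

\begin{lemma}\label{lem:facet}
If a facet of $\bd$ has a certificate, then so does $\bd$.
\end{lemma}

\begin{proof}
Let $(q',a')$ be a certificate for the facet $\bd'$. The set $Z^\circ\cup Z'^\circ$ is smooth and contains $Z'^\circ$ as a divisor. This follows from the normality of Schubert varieties in case (a), and from Lemma~\ref{lem:orbits}(iv) in case (b). By (F), restriction of sections gives a map $Y(\bd')\to Y(\bd)$. Let $q$ be the image of $q'$.

In case (a), a word for $\bd'$ is obtained by deleting one letter of $\mathbf u$ and the corresponding letter of $\bar{\mathbf u}$. In case (b), choose $\mathbf v$ to begin with $s_\alpha$ and delete that letter. Let $b$ be the coefficient in $\hL$ of the deleted letter or letters. Let $a$ be the least common multiple of $a'$ and the denominator of $b$.

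(C1). Let $\sigma$ be $n$-integral and nonzero at $q$. Then $Z'^\circ$ is not a component of its divisor, so $n\Div\sigma$ is a Cartier divisor on $Z^\circ\cup Z'^\circ$. The restriction of $\sigma$ to $Z'$ is therefore $n$-integral. It is nonzero at $q'$, so $a'$ divides $n$.

It remains to see that $nb\in\ZZ$. In case (b) we have $b=\langle\delta,\alpha^\vee\rangle$, and Lemma~\ref{lem:int} applies to $\bd'$. In case (a), fix $y\in O$ and pull $\sigma$ back to the Bott--Samelson resolution, given by $\mathbf u$, of the Schubert variety over $y$. There the boundary divisors $D_i$ form a basis of the Picard group, and $L=\sum_ib_iD_i$. As in Proposition~\ref{prop:ext}(i) we get $nb_i\equiv n\ord_{D_i}\sigma\pmod\ZZ$. For the deleted letter this order is zero.

(C2). By Proposition~\ref{prop:ext}(ii), the section $\hat\sigma'$ for $\bd'$ extends to an $a$-integral $\QQ$-section $\hat\sigma$ on $\hZ$. A Bott--Samelson resolution is an isomorphism over the cells of codimension at most one. Hence $\iota$ extends to a morphism $Z^\circ\cup Z'^\circ\to\hZ$, which restricts to the map $\iota'$ of $\bd'$. Since $\iota'^*\hat\sigma'\neq0$, we get $\iota^*\hat\sigma\neq0$.
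\end{proof}

\subsection{Exchanging a reflection}
Let $\alpha\in J$ and $s=s_\alpha$. Suppose that $us<u$ and that $\alpha$ is a complex ascent or a noncompact root for $O$. Then
\[
\bd^+=(us,O^+,\lambda,\xi)
\]
is again a datum. We call the passage between $\bd$ and $\bd^+$ a \emph{complex} or a \emph{noncompact exchange}.

\begin{lemma}\label{lem:exchange}
The datum $\bd$ is effective if and only if $\bd^+$ is. If $\bd^+$ has a certificate, then so does $\bd$. For a complex exchange the converse holds as well.
\end{lemma}

\begin{proof}
For $(x,y)\in Z^\circ$ let $y^+$ be the unique flag with $\pos(x,y^+)=us$ and $\pos(y^+,y)=s$. The map $\pi(x,y)=(x,y^+)$ commutes with the projections to $X\times X_J$.

For a complex exchange, $\pi$ is an isomorphism $Z^\circ\to Z^{+\circ}$ by Lemma~\ref{lem:orbits}(ii). One word serves for both data, and the two bundles $\hL$ and the two maps $\iota$ agree. All assertions follow from (B).

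Now let $\alpha$ be noncompact. Let $U\subseteq Z^\circ$ be the dense open set where $y^+\in O^+$. By Lemma~\ref{lem:orbits}(iii), the pairs $(y^+,y)$ which occur on $U$ form one $K$-orbit, and $U$ is a bundle of affine spaces over it. The map $\pi:U\to Z^{+\circ}$ is finite and \'etale of degree $1$ or $2$. By (B) and (F) it induces a surjection $Y(\bd)\to Y(\bd^+)$. This proves the first assertion.

Let $(q^+,a^+)$ be a certificate for $\bd^+$. Choose $q$ above $q^+$, and let $a$ be the least common multiple of $a^+$ and the denominator of $\langle\delta,\alpha^\vee\rangle$.

(C1). Let $\sigma$ be $n$-integral and nonzero at $q$. By Lemma~\ref{lem:int} we have $n\langle\delta,\alpha^\vee\rangle\in\ZZ$, so we must show that $a^+$ divides $n$. This is clear if $\pi$ has degree $1$. Otherwise let $\tau$ be the covering involution of $U$, which commutes with $K$. Write $\sigma^n=hg$ as in Lemma~\ref{lem:int}. The bundles $L$ and $\nu[x]$ both come from $Z^{+\circ}$. Every invariant unit on $U$ is constant, so $\tau$ preserves a power of $g$ up to sign. Put
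\[
h_\pm=\tfrac12(h\pm\tau^*h),\qquad\sigma_\pm=(h_\pm g)^{1/n}.
\]
Both $\sigma_\pm$ are bounded, and suitable powers of them are $\tau$-invariant. So each is either zero or an invariant $\QQ$-section for $\bd^+$. In the second case it is $n$-integral, because $\pi$ is \'etale. The inequality $|\sigma|^n\leq|\sigma_+|^n+|\sigma_-|^n$ holds on $Z$ by continuity. Hence one of $\sigma_\pm$ is nonzero at $q^+$, and $a^+$ divides $n$.

(C2). Let $\mathbf u^+$ be a reduced word for $us$, and use the word $\mathbf u^+s\mathbf v\bar{\mathbf u}^+$ for $\bd^+$. Let $D\subset\hZ^+$ be the divisor of the displayed letter $s$. Its coefficient is $-\langle\delta,\alpha^\vee\rangle$. If $\hat\sigma^+$ is the section in (C2) for $\bd^+$, then $a\Div\hat\sigma^+$ has an integer coefficient along $D$, by Proposition~\ref{prop:ext}(i).

The words $\mathbf v\theta(s)$ and $s\mathbf v$ are reduced and represent the same element of $\cW_J$. So $\hZ^\circ$ is also the open part of the variety of the word $\mathbf u^+ss\mathbf v\bar{\mathbf u}^+$. Forgetting the flag between the two letters $s$ gives a dominant $G$-morphism $\hZ^\circ\to\hZ^+$ over $X\times X_J\times X$. Its image meets no boundary divisor other than $D$. Hence $\hat\sigma^+$ pulls back to an $a$-integral $\QQ$-section $\hat\sigma$ of $\hL$. On $U$ we have $\iota^*\hat\sigma=\pi^*(\iota^+)^*\hat\sigma^+\neq0$.
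\end{proof}

\subsection{Dividing by the boundary}
Call $\bd$ \emph{reduced} if the following three conditions hold:
\begin{itemize}
\item $O$ has no complex descent;
\item $us_\alpha>u$ for every real simple root $\alpha$;
\item $\xi+t\eta$ is dominant for all small $t>0$.
\end{itemize}
In that case let $t_0\in(0,1]$ be the largest $t\leq1$ for which $\xi+t\eta$ is dominant. For rational $t\in[0,t_0]$ define the datum
\[
\bd_t=(u,O,(1-t)\lambda,\xi+t\eta).
\]

\begin{lemma}\label{lem:slide}
Let $\bd$ be reduced and effective. There is a rational $t\in[0,t_0]$ with the following properties:
\begin{enumerate}[label=(\roman*)]
\item $\bd_t$ is effective, and if it has a certificate then so does $\bd$;
\item either $t=t_0$, or $\bd_t$ has an effective facet.
\end{enumerate}
\end{lemma}

\begin{proof}
All the data $\bd_t$ have the same varieties $Z$ and $\hZ$. Denote their bundles by $L_t$ and $\hL_t$. By \eqref{eq:fix}, $v$ fixes $\xi+t\eta$ for small $t$, and so it fixes $\eta$. Thus $v^{-1}\delta+\theta\delta=v^{-1}(2\eta)=2\eta$, and the weight $\chi$ in \eqref{eq:coeff} is the same for all $t$. Therefore
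\[
\hL-\hL_t=t\sum_ib_iD_i .
\]
By Lemma~\ref{lem:orbits}(v) and the condition on $u$, the word $\mathbf u\mathbf v$ is reduced. Hence all $b_i\geq0$. Let $\hat f$ be the $\QQ$-section with divisor $\sum_ib_iD_i$, and put $f=(\iota^*\hat f)^{1/2}$. By (B), $f^t$ is an invariant $\QQ$-section of $L-L_t$ on $Z$. It has no zeros on $Z^\circ$.

Let $\sigma_1,\dots,\sigma_e$ be the $\QQ$-sections of $L$ given by a set of homogeneous generators of $R(Z)$. Take the largest $t\in[0,t_0]$ for which all $\sigma_i/f^t$ are regular on $Z$. This number is rational, and every invariant $\QQ$-section of $L$ is divisible by $f^t$. So multiplication by $f^t$ is a bijection from the invariant $\QQ$-sections of $L_t$ to those of $L$. It identifies $Y(\bd_t)$ with $Y(\bd)$ and preserves $n$-integrality. Multiplication by $\hat f^t$ carries (C2) from $\bd_t$ to $\bd$. This proves (i).

If $t<t_0$, some $\sigma_i/f^t$ does not vanish identically on some prime divisor contained in $Z\setminus Z^\circ$. By Lemma~\ref{lem:orbits}(v), $Z$ is a bundle of Schubert varieties over the smooth variety $\overline O$, and each such divisor belongs to a facet. This proves (ii).
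\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Existence of certificates}

\begin{proposition}\label{prop:cert}
Every effective datum has a certificate.
\end{proposition}

\begin{proof}
Suppose first that $\lambda=0$. An invariant $\QQ$-section of $\xi[y]$ is constant on the projective fibres over $O$, so it gives an invariant $\QQ$-section on $O$. Hence $\xi\in(1-\theta_O)P_\QQ$. As $\theta_O\xi=\xi$, we get $\xi=0$. Then $\hL=0$, and we may take $a=1$ and $\hat\sigma=1$.

In general, attach to a datum the triple
\[
\bigl(\dim Z,\ \dim P_\QQ^{\theta_O},\ \kappa\bigr),\qquad\kappa=\#\{\beta\in\Phi:\langle\xi,\beta^\vee\rangle>0>\langle\eta,\beta^\vee\rangle\}.
\]
Suppose that the proposition fails. Call a counterexample \emph{minimal} if its triple is lexicographically least. A complex exchange replaces $(\theta_O,\xi,\eta)$ by $(s\theta_Os,s\xi,s\eta)$ and preserves $\dim Z$. By Lemma~\ref{lem:exchange} it takes minimal counterexamples to minimal counterexamples, in both directions. We claim that every minimal counterexample has the following property:
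\begin{equation}\label{eq:claim}
\text{if $\alpha\in J$ and $us_\alpha<u$, then $\alpha$ is a complex ascent for $O$.}
\end{equation}
Indeed, $\alpha$ cannot be noncompact, since a noncompact exchange preserves $\dim Z$ and lowers $\dim P_\QQ^{\theta_O}$. If $\alpha$ is neither noncompact nor a complex ascent, then $\overline O$ is a union of $\alpha$-lines. The facet $(us_\alpha,O,\lambda,\xi)$ then has the same image in $X\times X_J$ as $\bd$, so it is effective by (F). By minimality it has a certificate, and Lemma~\ref{lem:facet} gives a contradiction.

We now turn a minimal counterexample into a reduced one by complex exchanges.

\emph{Step 1.} By \eqref{eq:claim} we can shorten $u$ until $u\alpha>0$ for all $\alpha\in J$. The following condition then holds vacuously:
\begin{equation}\label{eq:star}
\langle\eta,\beta^\vee\rangle>0\quad\text{for all }\beta\in\Phi_J^+\text{ with }u\beta<0 .
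\end{equation}

\emph{Step 2.} Assume \eqref{eq:star}, and suppose that $\langle\eta,\alpha^\vee\rangle<0$ for some $\alpha\in J$. Then $u\alpha>0$, so $\langle\delta,\alpha^\vee\rangle\geq0$. Put $\beta=\theta_O\alpha\in\Phi_J$. The definition of $\eta$ gives $\langle\delta,\beta^\vee\rangle<0$, so $u\beta<0$. Also $\langle\eta,\beta^\vee\rangle=\langle\eta,\alpha^\vee\rangle<0$. This equality shows that $\beta\neq-\alpha$, and \eqref{eq:star} shows that $\beta<0$. Thus $\alpha$ is a complex descent.

Perform the exchange which replaces $u$ by $us_\alpha$ and lowers $O$. It replaces $\eta$ by $s_\alpha\eta$. It preserves \eqref{eq:star}, because the inversions of $us_\alpha$ are $\alpha$ and the images under $s_\alpha$ of the inversions of $u$. Since $\dim O$ drops each time, we reach a datum with $\langle\eta,\alpha^\vee\rangle\geq0$ for all $\alpha\in J$. Then $\xi+t\eta$ is dominant for small $t>0$.

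\emph{Step 3.} Suppose that $O$ still has a complex descent $\alpha$. Then $s_\alpha\leq v$, and $v$ fixes the dominant weights $\xi+t\eta$. So $s_\alpha$ fixes $\xi$ and $\eta$. By \eqref{eq:claim} we have $us_\alpha>u$, and an exchange lowers $O$ without changing $\eta$. Repeating this, we remove all complex descents. Real simple roots lie in $J$, so \eqref{eq:claim} shows that the resulting datum $\bd$ is reduced.

Take $t$ as in Lemma~\ref{lem:slide}. Then $\bd_t$ is a counterexample. It has no effective facet, by Lemma~\ref{lem:facet} and the minimality of $\dim Z$. Hence $t=t_0$. Moreover $t_0<1$, since the case $\lambda=0$ has been settled.

Passing from $\bd$ to $\bd_{t_0}$ replaces $(\xi,\eta)$ by $(\xi+t_0\eta,(1-t_0)\eta)$. Every root counted by the new $\kappa$ was counted by the old one. By the choice of $t_0$ there is a simple root $\alpha$ with $\langle\xi+t_0\eta,\alpha^\vee\rangle=0>\langle\eta,\alpha^\vee\rangle$, and this root is counted only by the old one. So $\kappa$ drops, which contradicts minimality.
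\end{proof}

\subsection{Saturation}

\begin{theorem}\label{thm:main}
Let $(\lambda,\mu)\in\cC$. There is a point $q\in Y$ with $m(2k(q)\lambda,2k(q)\mu)\neq0$. If $(\fg,\fk)$ is irreducible and $(\lambda,\mu)$ is compatible, then $m(2k\lambda,2k\mu)\neq0$ for some coefficient $k$ of the highest root of $\Sigma$. The number $120$ is a saturation factor for every symmetric pair.
\end{theorem}

\begin{proof}
The centralizer $T$ of $T_K$ in $G$ is a maximal torus. Extend the highest weight $\mu^*$ of $W(\mu)^*$ to a character $\nu$ of $T$, and put $\xi=\frac12(\nu+\theta\nu)$. A small generic $K$-dominant perturbation of $\mu^*$ determines a $\theta$-stable positive system of $G$, compatible with that of $K$, for which $\xi$ is dominant. Let $C\subseteq X$ be the corresponding closed orbit, and let $w_0$ be the longest element of $\cW$.

For the datum $\bd=(w_0,C,\lambda,\xi)$ we have $Z=X\times C$, and $L$ is the bundle of Section~\ref{sec:index}. So $Y(\bd)=Y\neq\emptyset$. Let $(q,a)$ be a certificate. If $h\in R_n$ does not vanish at $q$, then $h^{1/n}$ is $n$-integral, so $a$ divides $n$. Hence $a$ divides $k(q)$.

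Since $\lambda$ and $2\xi$ lie in $P$, the class $\hL$ is a line bundle, and $\iota^*\hL=2L$ as linearized line bundles. Let $\hat\sigma$ be as in (C2). By Proposition~\ref{prop:ext}(i), the divisor $a\Div\hat\sigma$ is integral on all of $\hZ$. It is therefore the divisor of an invariant section of $a\hL$. By (B), the pull-back of this section under $\iota$ is a nonzero element of $R_{2a}$. Thus $R_{2k(q)}\neq0$.

The second assertion now follows from Lemma~\ref{lem:index}. Every coefficient $k$ is at most $6$, so $2k$ divides $120$. Multiplicities for a product of pairs are products of multiplicities, and the last assertion follows.
\end{proof}

\begin{corollary}\label{cor:CH}
Let $d$ be a saturation factor, and let $(\lambda,\mu)$ be $d$ times a compatible pair. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $W(\mu)$ occurs in $V(\lambda)$;
\item $V(\lambda)$ occurs in $L^2(G_c/K_c,W(\mu))$;
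\item $\mu$ lies in the projection of the coadjoint orbit $G_c\lambda$.
\end{enumerate}
\end{corollary}

\begin{proof}
Frobenius reciprocity shows that (i) and (ii) are equivalent. Condition (iii) is invariant under dilation and says that $(\lambda/d,\mu/d)\in\cC$ \cite{BS00}. This is equivalent to (i) by the definition of $d$.
\end{proof}

\section{The classical cases}\label{sec:classical}

For a classical pair Theorem~\ref{thm:main} gives the saturation factor $4$. We now remove the extra factor $2$.

\subsection{Residue chains}
Let $\cX$ be a smooth projective variety. A \emph{residue chain} on $\cX$ consists of two things:
\begin{itemize}
\item irreducible closed subvarieties $\cX=Z_0\supset Z_1\supset\dots\supset Z_c$, where $Z_i$ is a divisor in $Z_{i-1}$ not contained in its singular locus;
\item a rational section $\Omega$ of $e\omega_{\cX}$, for some $e\geq1$, which has no zeros and has a pole of order $e$ along $Z_1$, whose residue has a pole of order $e$ along $Z_2$, and so on down to $Z_c$.
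\end{itemize}
We write $\Res\Omega$ for the last residue, a rational pluricanonical form on $Z_c$. The successive orders of vanishing along the $Z_i$ compose to a valuation of $\CC(\cX)$. Its value group is $\ZZ^c$, ordered lexicographically, and its residue field is $\CC(Z_c)$. We apply it to sections of a line bundle by trivializing the bundle at the generic point of $Z_c$.

If $K$ acts on $\cX$, we call the chain \emph{$K$-stable} when all $Z_i$ are $K$-stable and $Z_c$ is the flag variety of $K$. The form $\Omega$ need not be invariant.

\begin{proposition}\label{prop:chain}
Suppose that $X$ or $X\times C$ has a $K$-stable residue chain. Then for each $(\lambda,\mu)\in\cC$ there is a point $q\in Y$ with $m(k(q)\lambda,k(q)\mu)\neq0$.
\end{proposition}

\begin{proof}
Let $\cX$ be the variety in question and $\fv'$ the valuation of the chain. Its valuation ring is $K$-stable. So the filtration by $\fv'$ of the sections of a linearized line bundle is a finite chain of subspaces permuted by $K$. Each of them is therefore $K$-stable.

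We first prolong the chain. Consider the sections $h$ of $-e\omega_\cX$ with $\fv'(h\Omega)\geq0$, and send $h$ to $(h\Omega)|_{Z_c}/\Res\Omega$. This map is linear. It is $K$-equivariant, since its nonzero values are the sections $1/\Res(h^{-1})$. Its image is a nonzero finite dimensional $K$-stable space of rational sections of $-e\omega_{Z_c}$. By homogeneity and the Borel--Weil theorem, this image is $H^0(Z_c,-e\omega_{Z_c})$.

So we may change $\Omega$ to make $\Res\Omega$ the $e$-th power of the form on $Z_c$ with simple poles along the Schubert divisors and the opposite Schubert divisors. This form has successive simple poles along a maximal chain of Schubert varieties; see the proof of Lemma~\ref{lem:schubert} below. We obtain a residue chain ending in a point. Its valuation $\fv$ refines $\fv'$.

Let $M=\lambda[x]$ on $\cX$, so that $H^0(nM)=V(n\lambda)$. Evaluation at a point of $C$ identifies $R_n$, compatibly with products, with the space of $K$-highest weight vectors of weight $n\mu$ in $H^0(nM)$. Thus $\CC(Y)\subseteq\CC(\cX)$. Let $q\in Y$ be the centre of $\fv$. Replacing $(\lambda,\mu)$ by $k(q)(\lambda,\mu)$, we may assume $k(q)=1$.

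For large $n$ there are then $\sigma\in R_n$ and $\sigma'\in R_{n+1}$ which do not vanish at $q$. The function $\sigma'^n/\sigma^{n+1}$ is a unit at $q$. So $\fv(\sigma)=na$ and $\fv(\sigma')=(n+1)a$, where $a=\fv(\sigma'/\sigma)$. By Proposition~\ref{prop:root}, some section of $M$ has value $a$.

The corresponding step of the $\fv'$-filtration of $V(\lambda)$ thus has a nonzero graded quotient. By complete reducibility there is a $K$-highest weight vector $h\in V(\lambda)$ with $n\fv'(h)=\fv'(\sigma)$. The function $h^n/\sigma$ induces a nonzero rational function on $Z_c$ which is an eigenvector of a Borel subgroup of $K$. Such a function is constant, since the unipotent radical has a dense orbit. So $h$ has weight $\mu$.
\end{proof}

\begin{lemma}\label{lem:schubert}
Suppose that for some $\theta$-stable positive system of $G$ one has $\langle\rho,\gamma^\vee\rangle\leq2$ for all simple coroots $\gamma^\vee$ of $K$. Then $X\times C$ has a $K$-stable residue chain.
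\end{lemma}

\begin{proof}
Consider $\{\pos(x,y)=w\}$ as a bundle over the second factor. By \eqref{eq:canonical} it carries a $G$-invariant relative volume form $\varphi_w$ with values in $\rho[x]-\rho[y]$. This form is unique up to a scalar and has a simple pole along each Schubert divisor. By uniqueness, its residue along the divisor of $w'$ is $\varphi_{w'}$. For fixed $y$, dividing $\varphi_{w_0}$ by the equation of the opposite Schubert divisors gives the form used above.

Embed $C$ in $X$ as the closed orbit given by the positive system. By hypothesis the bundle $\rho[x]-\rho[y]-\omega_C$ on $X\times C$ is globally generated. Choose a section $h$ of it which is nonzero on the diagonal copy of $C$, and put $\Omega=\varphi_{w_0}/h$. For a maximal chain $w_0>w_1>\dots>1$ in $\cW$, let $Z_i$ be the closure of $\{(x,y)\in X\times C:\pos(x,y)=w_i\}$. This is the required chain.
\end{proof}

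\subsection{Split pairs}
The hypothesis of Lemma~\ref{lem:schubert} usually fails when $\fk$ is orthogonal. There we use a chain of $K$-orbit closures.

\begin{lemma}\label{lem:split}
For the pairs $\fso_n\subset\fsl_n$, $\fso_{n+1}+\fso_n\subset\fso_{2n+1}$ and $\fso_n+\fso_n\subset\fso_{2n}$, the variety $X$ has a $K$-stable residue chain.
\end{lemma}

\begin{proof}
Use the standard coordinates $e_1,\dots,e_n$ for the types $A_{n-1}$, $B_n$, $D_n$. In these three cases let $\alpha_*$ be the simple root
\[
e_{\lfloor n/2\rfloor}-e_{\lfloor n/2\rfloor+1},\qquad e_n,\qquad e_{n-1}+e_n,
\]
respectively, and put $\nu=\rho-\varpi_{\alpha_*}$.

\emph{Pole orders.} Suppose that an orbit $O$ carries an invariant $\QQ$-section $\varphi$ of $\omega_O+\nu[y]$. It is unique up to a scalar. Let $\alpha\in\Pi$ satisfy $\theta_O\alpha<0$. On an $\alpha$-line meeting $O$, the pole orders of $\varphi$ at the points outside $O$ add up to $2-\langle\nu,\alpha^\vee\rangle$. So a complex descent $\alpha\neq\alpha_*$ gives a simple pole.

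Now let $\alpha$ be real, and assume
\begin{equation}\label{eq:type}
\alpha\notin(1-\theta_O)Q .
\end{equation}
Then a $\theta$-stable maximal torus of the adjoint group fixing $y\in O$ contains a $\theta$-fixed element $t$ with $\alpha(t)=-1$. This element normalizes $K$ and preserves $O$ and $\Div\varphi$. It acts on the $\alpha$-line through $y$ as a nontrivial involution fixing $y$, so it interchanges the two points outside $O$. The two pole orders are therefore equal. They are $1$ if $\alpha=\alpha_*$ and $\frac12$ otherwise.

On the open orbit $\theta_O=-1$ and the stabilizers are finite. So $\varphi$ exists there, and \eqref{eq:type} holds for all simple roots. By Lemma~\ref{lem:orbits}(v), this section $\varphi_0$ has no zeros on $X$.

\emph{The chain.} Starting from the open orbit, we take residues in rounds. A round begins at an orbit $O$ for which $\alpha_*$ is real and satisfies \eqref{eq:type}. Let $I$ be the set of real simple roots of $O$. Take the residue along an orbit obtained by lowering $O$ with $\alpha_*$. Its involution is $s_\beta\theta_O$, with $\beta=\alpha_*$.

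Whenever $\gamma\in I\setminus\{\alpha_*\}$ satisfies $\langle\beta,\gamma^\vee\rangle<0$, the root $\gamma$ is a complex descent for the current orbit, because $s_\beta\theta_O\gamma=-s_\beta\gamma$. We take the corresponding residue, which replaces $\beta$ by $s_\gamma\beta$. The round ends when no such $\gamma$ is left.

By induction, the $i$-th round ends with $\beta=e_i-e_{n+1-i}$, $e_i$ or $e_{2i-1}+e_{2i}$, respectively. The involution then acts by
\[
e_j\leftrightarrow-e_{n+1-j},\qquad e_j\mapsto e_j,\qquad e_{2j-1}\leftrightarrow e_{2j}\qquad(j\leq i),
\]
respectively, and by $-1$ on the other basis vectors. It has no complex descent. If $\alpha_*$ is still real, it has an odd coordinate at one of these other basis vectors, so \eqref{eq:type} holds and a new round can begin.

In types $A$ and $B$ the last orbit has no real root, so it is closed. We take for $\Omega$ a power of $\varphi_0/h$, where $h\in V(\nu)$ is nonzero on that orbit.

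\emph{The last steps in type $D$.} Here the last orbit $O$ has the pairwise orthogonal real simple roots $I=\{e_{2j-1}-e_{2j}:2j\leq n\}$. They satisfy \eqref{eq:type}, since a vector $z\in\ZZ^n$ with $(1-\theta_O)z\in I$ has odd coordinate sum. By Lemma~\ref{lem:orbits}(v), $\overline O$ is a $(\PP^1)^I$-bundle over a closed orbit, which is simply connected. So each $\alpha\in I$ contributes two disjoint boundary divisors, and the current form has poles of order $\frac12$ along them. Choose one of them, $D_\alpha$, for each $\alpha$. Their intersection is a closed orbit $C'$, and we continue the chain by intersecting with the $D_\alpha$ in turn.

For $\alpha\in I$, lift $\theta$ to an involution of the line bundle of $\varpi_\alpha$. It fixes $C'$ pointwise and acts on the fibres there by a sign. It acts nontrivially on the $\alpha$-lines through $C'$. So there is an eigenvector $h_\alpha\in V(\varpi_\alpha)$ of the opposite sign which is nonzero on such a line. This section vanishes on $C'$. Its degree is $1$ on the $\alpha$-factor of $(\PP^1)^I$ and $0$ on the others. Hence its divisor on $\overline O$ is $D_\alpha$ plus a divisor pulled back from the base.

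Let $h$ be a $\QQ$-section on $X$ for the dominant weight $\nu-\frac12\sum_{\alpha\in I}\varpi_\alpha$ which is nonzero on $C'$. A power of $\varphi_0/(h\prod_{\alpha\in I}h_\alpha^{1/2})$ is the required form $\Omega$.
\end{proof}

\subsection{The unitary, orthogonal and symplectic cases}

\begin{theorem}\label{thm:classical}
Let $(\fg,\fk)$ be classical, and let $(\lambda,\mu)\in\cC$ be compatible. Then $m(2\lambda,2\mu)\neq0$.
\end{theorem}

\begin{proof}
We may assume that the pair is irreducible. Then every $k(q)$ divides $2$, by Lemma~\ref{lem:index}. By Proposition~\ref{prop:chain}, the theorem holds whenever Lemma~\ref{lem:schubert} or Lemma~\ref{lem:split} applies.

Lemma~\ref{lem:schubert} applies in the group case, where $\langle\rho,\gamma^\vee\rangle=2$. It also applies when $K$ is a Levi subgroup of $G$, where one can arrange $\langle\rho,\gamma^\vee\rangle=1$. By Cartan's classification \cite[Ch.~X]{Hel78}, the following pairs remain.

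\emph{The unitary case.} The pair $\fso_n\subset\fsl_n$ is covered by Lemma~\ref{lem:split}. For $\fsp_{2n}\subset\fsl_{2n}$, each simple coroot of $\fk$ is a simple coroot of $\fg$ or a sum of two, so Lemma~\ref{lem:schubert} applies.

\emph{The orthogonal case.} Let $\fk=\fso_{n_1}+\fso_{n_2}\subset\fso_{n_1+n_2}$ with $n_1\leq n_2$. Compare it with the pair obtained by replacing $n_1$ by $n_1+2$. Add a new first coordinate $b$ to $\lambda$ and to the first component of $\mu$. Here $b$ is large, and congruent modulo $\ZZ$ to the coordinates of $\lambda$. The new weights $\tilde\lambda,\tilde\mu$ are dominant and compatible.

The sum of the weight spaces of $V(N\tilde\lambda)$ with first coordinate $Nb$ is $V(N\lambda)$. It is killed by all root vectors with positive first coordinate. Hence $m(N\tilde\lambda,N\tilde\mu)=m(N\lambda,N\mu)$ for all $N$. Repeating this step, we reach $|n_1-n_2|\leq1$, where Lemma~\ref{lem:split} applies.

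\emph{The symplectic case.} Let $\fk=\fsp_{2n_1}+\fsp_{2n_2}\subset\fsp_{2n}$ with $n_1\leq n_2$. Here $\rho=(n,\dots,2,1)$. Choose the positive system so that the coordinates at which $\rho$ takes the values $1,3,\dots,2n_1-1$ belong to the first summand. Then $\langle\rho,\gamma^\vee\rangle\in\{1,2\}$ for all simple coroots of $\fk$, and Lemma~\ref{lem:schubert} applies.
\end{proof}

Theorem~\ref{D} follows from Corollary~\ref{cor:CH} and Theorems~\ref{thm:main} and~\ref{thm:classical}.

\appendix

\section{Roots of leading terms}\label{app:frob}

\begin{proposition}\label{prop:root}
Let $\cX$ be a smooth complex projective variety with a residue chain ending in a point, and let $\fv$ be its valuation. Let $M$ be a line bundle and $n\geq1$. Suppose that $\sigma\in H^0(nM)$ and $\sigma'\in H^0((n+1)M)$ have values $na$ and $(n+1)a$. Then some section of $M$ has value $a$.
\end{proposition}

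\begin{proof}
Let $r=\dim\cX$. Choose $t_1,\dots,t_r\in\CC(\cX)$ such that $t_i$ restricts successively to a uniformizer of $Z_i$ in $Z_{i-1}$. Write $dt/t=\bigwedge_idt_i/t_i$. The condition on the residues says that $\Omega=g\,(dt/t)^e$ with $\fv(g)=0$. Since the residue field of $\fv$ is $\CC$, the space $H^0(M)$ has a basis $h_1,\dots,h_N$ with distinct values $a_1,\dots,a_N$.

Choose a smooth projective birational model over $\cX$ on which the divisors of the $t_i$, the $h_j$, $g$, $\sigma$ and $\sigma'$ are supported on one simple normal crossing divisor. Take adapted local coordinates $z_1,\dots,z_r$ at the centre of $\fv$. Each of our functions and sections is then a monomial in $z$ times a unit. The values $\fv(t_i)$ form a basis of $\ZZ^r$, so the values $\fv(z_i)$ do too. We express all values in the latter basis. Up to units we then have
\[
\sigma=z^{na},\qquad\sigma'=z^{(n+1)a},\qquad h_j=z^{a_j},\qquad\Omega=(dz/z)^e .
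\]

All these data are defined over a finitely generated subring of $\CC$. Reduce them to an algebraically closed field of large characteristic $p\equiv1\pmod e$, in such a way that the displayed formulas persist and the $h_j$ remain a basis of $H^0(M)$. Write $p=in+i'(n+1)$ with $i,i'\geq0$. Then
\[
\sigma^i\sigma'^{\,i'}\,\Omega^{-(p-1)/e}
\]
is a global section of $pM+(1-p)\omega_\cX$. Locally it is a unit times $z^{pa}(z_1\cdots z_r)^{p-1}(dz)^{1-p}$.

The trace of the Frobenius morphism maps $H^0(pM+(1-p)\omega_\cX)$ to $H^0(M)$. It is defined on the function field, so it can be computed in the coordinates $z$. There it sends $z^{pb}(z_1\cdots z_r)^{p-1}(dz)^{1-p}$ to $z^b$, kills all other monomials, and takes $p$-th roots of scalars \cite[\S1.3]{BrK05}. We obtain a section of $M$ which is locally $z^a$ times a unit. It is a linear combination of the $h_j$. Comparing lowest terms for a monomial order gives $a=a_j$ for some $j$.
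\end{proof}

\section{Tables}\label{app:tab}

For an inner involution of a simple Lie algebra, $\Sigma$ is the root system of $\fg$. In the group case it is the root system of $\fk$. For the outer involutions of $A_{2n-1}$, $A_{2n}$, $D_n$, $E_6$ it has type $C_n$, $BC_n$, $B_{n-1}$, $F_4$, respectively. In Table~\ref{tab}, every compatible $(\lambda,\mu)\in\cC$ satisfies $m(N\lambda,N\mu)\neq0$ for at least one $N$ in the third column. The last column is a saturation factor.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
$\Sigma$ & Coefficients of the highest root & $N$ & $d$\\
\hline
$A,B,C,BC,D$ & at most $2$ & $2$ & $2$\\
\hline
$G_2$ & $2,3$ & $4,6$ & $12$\\
\hline
$F_4$ & $2,3,4$ & $6,8$ & $24$\\
\hline
$E_6$ & $1,2,3$ & $4,6$ & $12$\\
\hline
$E_7$ & $1,2,3,4$ & $6,8$ & $24$\\
\hline
$E_8$ & $2,3,4,5,6$ & $8,10,12$ & $120$\\
\hline
\end{tabular}
\medskip
\caption{Dilations and saturation factors for irreducible symmetric pairs.}\label{tab}
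\end{table}

\end{document}
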